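\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=true]{hyperref}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\arsinh}{arsinh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Critical self-avoiding walk on honeycomb cylinders:\\
the Duplantier--Saleur winding law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the winding angle $\theta$ of the critical self-avoiding
walk crossing a honeycomb cylinder of circumference $L$ and conformal
modulus $t$. As $t\to\infty$, $\theta/\sqrt t$ is asymptotically
normal, and we prove that the limiting variance is $8/3+O(L^{-c})$.
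This establishes, for long cylinders, a prediction of Duplantier and
Saleur (1988). The same holds for the open strand of the loop $O(n)$
model on both branches of Nienhuis' line, $0\le n\le2$, with the
predicted SLE parameter $\kappa$ in place of $8/3$. We also show that
the cumulant generating function per unit modulus tends to
$\kappa a^2/2$ near the origin. The proof uses the Bethe ansatz with
a complex twist, and assumes no scaling limit.
\end{abstract}

\section{Introduction}

The self-avoiding walk (SAW) is the basic lattice model of a polymer
chain. In two dimensions, Nienhuis \cite{N} predicted its critical
behavior by viewing it as the case $n=0$ of the loop $O(n)$ model on
the honeycomb lattice. His value $1/\sqrt{2+\sqrt2}$ for the critical
weight was proved by Duminil-Copin and Smirnov \cite{DCS}. The scaling
limit is conjectured to be SLE$_{8/3}$, see \cite{LSW}.

This paper concerns the winding of the walk. Fisher, Privman and
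Redner \cite{FPR} argued that the winding angle of a planar SAW about
its starting point is Gaussian with logarithmic variance. Using the
Coulomb gas and conformal invariance, Duplantier and Saleur \cite{DS}
predicted the constant: the variance should be $2\log N$ after $N$
steps, or $\frac83\log R$ at distance $R$. In conformally invariant
terms, the walk should gain variance $8/3$ per unit of modulus of the
annulus or cylinder that it crosses. For a strand of the $O(n)$ model
the predicted constant is, in today's notation, the SLE parameter
$\kappa$.

The earlier work closest to ours falls into three groups.

\begin{itemize}
\item \emph{Winding of other curves.} Schramm \cite{Sch} proved the
Gaussian law with constant $\kappa$ for radial SLE$_\kappa$. Lattice
results include Kenyon's winding variance for branches of the uniform
spanning tree \cite{Ken} and Yao's central limit theorem (CLT) for
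percolation arms \cite{Yao}.

\item \emph{Self-avoiding walk.} On a cylinder of fixed width, limit
theorems follow from the Perron--Frobenius theorem, as in Alm and
Janson \cite{AJ}, but this does not identify the constants. Recent
preprints \cite{OAI} obtain the diameter exponent $3/4$ on the
honeycomb lattice, the order of the strip-crossing mass, and exponents
for polygons on cylinders. To our knowledge, the winding constant has
not been obtained for SAW, either in the plane or on cylinders.

\item \emph{Bethe ansatz.} Baxter \cite{Bax} solved the honeycomb
model by the Bethe ansatz, and exponents were extracted in
\cite{BB,WBN}. These computations assume the location of the Bethe
roots of the leading eigenvalue. For the six-vertex model such
assumptions have been proved, see Kozlowski \cite{Koz} and
Duminil-Copin, Kozlowski, Krachun, Manolescu and Tikhonovskaia
\cite{DKKMT}. Complex deformations of the roots of square ice are
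studied by Bufetov and Obukhov \cite{BO}.
\end{itemize}

We prove the Duplantier--Saleur law on long cylinders. Section
\ref{s11} defines the model, and Section \ref{s12} states the results
and outlines their proofs. Section \ref{s2} introduces the transfer
matrix and some integral kernels. In Section \ref{s3} we find the
Bethe roots of the Perron eigenvalue. In Section \ref{s4} we study
their dependence on the twist and deduce the winding law.

\subsection{The model and notation}\label{s11}

Take the triangular lattice with unit edges, one family of which is
horizontal. For integers $L\ge2$ and $M\ge1$, consider the strip
$0\le\Im z\le\sqrt3M/2$ modulo $z\mapsto z+L$. This cylinder has $M$
rows of $2L$ triangles, and the triangles are the vertices of a
honeycomb lattice. The midpoints of the horizontal edges are called
\emph{nodes}.

A \emph{configuration} consists of a self-avoiding honeycomb path
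$\Gamma$, from a fixed node of the bottom circle to any node of the
top circle, and a set of simple loops disjoint from $\Gamma$ and from
each other. We give it probability proportional to
\[
x^{\#\{\text{visited triangles}\}}\,n^{\#\{\text{loops}\}},
\qquad 0^0:=1,
\]
and write $P$ and $E$ for this law and its expectation. The parameters
are
\begin{equation}\label{par}
n=-2\cos4\lambda,\qquad x=\frac1{2\cos\lambda},\qquad
\kappa=\frac{2\pi}{\pi-2\lambda},\qquad
\frac\pi8\le\lambda\le\frac{3\pi}8 .
\end{equation}
This covers both branches $x=(2\pm\sqrt{2-n})^{-1/2}$, $0\le n\le2$,
and $n=-2\cos(4\pi/\kappa)$. For $\lambda=\pi/8$ there are no loops,
$\Gamma$ is the \emph{critical SAW}, and $\kappa=8/3$.

The map $z\mapsto e^{2\pi iz/L}$ takes the cylinder to an annulus.
The logarithm of the ratio of its radii is the \emph{modulus}
\[
t:=\sqrt3\,\pi M/L .
\]
The \emph{winding angle} $\theta$ is the increment of the argument
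along the image of $\Gamma$, that is, $2\pi/L$ times the horizontal
displacement of a lift of $\Gamma$. By reflection, its law is
symmetric.

Throughout, $m:=L-1$ and $\beta:=1/2-\lambda/\pi=1/\kappa$. Positive
constants $c,C$, and those implicit in $O(\cdot)$ and $\asymp$, may
depend on $\lambda$ but not on $L$ or $M$. Vectors carry the supremum
norm, and matrices the associated operator norm.

\subsection{Main results}\label{s12}

In all statements $\lambda\in[\pi/8,3\pi/8]$ is fixed.

\subsubsection{Variance of the winding angle}

\begin{theorem}\label{t1}
For every $L$ the limit $\sigma_L^2:=\lim_{M\to\infty}\Var[\theta]/t$
exists, and $\theta/\sqrt t\to_d N(0,\sigma_L^2)$ as $M\to\infty$.
Moreover,
\[
|\sigma_L^2-\kappa|\le CL^{-c}.
\]
In particular, $\sigma_L^2\to8/3$ for the critical SAW.
\end{theorem}

\begin{remark}
For $L=2$, each row moves the path by $\pm1/2$ with weight $x^2$ or by
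$\pm3/2$ with weight $x^4$. Hence
$\sigma_2^2=\frac{\pi}{2\sqrt3}\frac{1+9x^2}{1+x^2}$, which for SAW is
already $2.55\ldots$
\end{remark}

\begin{remark}
The length of the cylinder tends to infinity before its circumference.
We expect the same law whenever $L\to\infty$ and $M/L\to\infty$, but we
do not prove this. Nor do we prove the version of the prediction for
walks in the plane.
\end{remark}

\subsubsection{Exponential moments}

The next theorem shows that the winding is Gaussian in a sense that
goes beyond the CLT.

\begin{theorem}\label{t2}
The limit $\psi_L(a):=\lim_{M\to\infty}t^{-1}\log E[e^{a\theta}]$
exists for all real $a$. There is $a_0>0$ such that, for all large
$L$, $\psi_L$ extends holomorphically to the disc $|a|<a_0$ and
satisfies there
\[
\left|\psi_L(a)-\frac\kappa2a^2\right|\le CL^{-c}.
\]
\end{theorem}

\begin{corollary}\label{c1}
For each $k\ge3$, the $k$-th cumulant of $\theta$ divided by $t$ has a
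limit as $M\to\infty$, and this limit tends to $0$ as $L\to\infty$.
For $0<\zeta<\kappa a_0$,
\[
\lim_{L\to\infty}\lim_{M\to\infty}\frac1t\log P[\theta\ge\zeta t]
=-\frac{\zeta^2}{2\kappa}.
\]
For the critical SAW the right side is $-3\zeta^2/16$.
\end{corollary}

\subsubsection{Ideas of the proofs}

The function $\psi_L$ is given by the Perron eigenvalue of a twisted
transfer matrix. We analyze this eigenvalue in three steps.

\begin{itemize}
\item First, we construct a real solution of the Bethe equations whose
Jacobian has an inverse bounded uniformly in $L$. For
$\lambda\ge\pi/6$ we use the convexity argument of Yang and Yang
\cite{YY} and a maximum principle. For SAW the kernel changes sign and
this argument is not available, so we use an explicit contraction.

\item Second, we show that this solution gives the Perron eigenvalue.
As in \cite{YY,DKKMT} we continue analytically in $\lambda$, here from
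the percolation point $\lambda=\pi/3$. We avoid Bethe vectors, which
might vanish. Instead we characterize eigenvalues by fusion
identities, an idea from the off-diagonal Bethe ansatz \cite{Hao}, near
infinite twist, a degeneration familiar from proofs of completeness
\cite{TV}.

\item Third, the bound on the Jacobian gives holomorphic control of
the eigenvalue on a disc of twists that does not shrink with $L$. On
the real diameter of this disc, the two ends of the set of roots
decouple, and each contributes an explicit square. This last
computation is a real-variable form of the antisymmetry argument of
\cite{KBP,DdV}.
\end{itemize}

The only result on the model that we use without proof is Proposition
\ref{fusion}.

\section{Preliminary definitions and results}\label{s2}

\subsection{The transfer matrix}

A \emph{link state} on a circle with $L$ nodes is drawn in the
half-cylinder below the circle. One node, the \emph{defect}, is joined
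to $-\infty$ by a vertical line. Some other nodes are paired by arcs,
which avoid this line and each other. The remaining nodes are vacant.
Let $\mathsf e_j$ be the state with defect $j$ and no arcs.

We use nine square tiles, on which strands join midpoints of sides.
Their weights depend on a complex parameter $u$:
\[
\begin{array}{ll}
\text{empty tile}&\sin2\lambda\sin3\lambda+\sin u\sin(3\lambda-u),\\
\text{one arc, at the NW or SE corner}&\sin2\lambda\sin(3\lambda-u),\\
\text{one arc, at the NE or SW corner}&\sin2\lambda\sin u,\\
\text{a horizontal or vertical segment}&w_0(u):=\sin u\sin(3\lambda-u),\\
\text{two arcs, at NW and SE}&w_1(u):=\sin(2\lambda-u)\sin(3\lambda-u),\\
\text{two arcs, at NE and SW}&w_{-1}(u):=\sin u\sin(u-\lambda).
\end{array}
\]
Let $\xi_1,\dots,\xi_L\in\mathbb C$, and let $\omega\neq0$ be the
\emph{twist}. The matrix $T(u)$ puts a periodic row of $L$ tiles on
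top of a link state, in all ways in which the strands match. The
$l$-th tile has parameter $u-\xi_l$. Each closed loop gives a factor
$n$. The side between tiles $L$ and $1$, continued downwards, is the
\emph{seam}. Each crossing of the seam by the defect line gives
$\omega$ if it is to the right, and $\omega^{-1}$ if it is to the left.

Take $\xi=0$ and $u=\lambda$, and divide by the weight of the empty
tile. The six weights above become $1,x,x^2,x^2,x^2,0$. Shear each
tile into a rhombus with angle $\pi/3$ at NW and SE, and cut it into
two equilateral triangles. We recover the model of Section \ref{s11},
whose transfer matrix is therefore
\[
\mathsf T(\omega):=(2\sin^22\lambda\cos\lambda)^{-L}\,T(\lambda)|_{\xi=0}.
\]
The shear moves each row by $-1/2$. So the sum of the weights of all
configurations, each multiplied by $e^{a\theta}$, is
\begin{equation}\label{part}
e^{-\pi aM/L}\sum_{j=1}^Le^{2\pi a(j-1)/L}
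\langle\mathsf e_j,\mathsf T(e^{2\pi a})^M\mathsf e_1\rangle .
\end{equation}

Let $\mathcal C$ be the set of link states that can be produced from
$\mathsf e_1$ by rows of triangles. Its span is invariant under
$\mathsf T(\omega)$.

\begin{lemma}\label{perron}
For $\lambda$ as in \eqref{par} and $\omega>0$, the restriction of
$\mathsf T(\omega)$ to $\mathcal C$ is a primitive nonnegative matrix.
Denote its Perron eigenvalue by $\mu(\omega)$. For $\lambda=\pi/3$ we
have $\mu(1)=2^L$, and this is an algebraically simple eigenvalue of
the whole matrix $\mathsf T(1)$.
\end{lemma}

\begin{proof}
A row is a ring of $2L$ vertices, attached alternately to lower and
upper nodes. Any $\mathsf e_j$ leads to any $\mathsf e_k$ in one row.
If a state has an arc, join the defect along the ring to the next
occupied node on its right, and send every other occupied node to the
upper node just to its right. This removes one arc and closes no loop.
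So every state leads to $\mathsf e_1$ with positive weight, even when
$n=0$. Conversely, $\mathsf e_1$ leads to every state of $\mathcal C$
with positive weight, because closed loops can be erased. This proves
primitivity.

For $\lambda=\pi/3$ we have $n=x=1$. Given the lower nodes, a row is a
set of edges of the ring with a prescribed parity at each of the $L$
lower vertices. There are $2^L$ such sets. Hence $2^{-L}\mathsf T(1)$
defines a Markov chain, whose only closed class is $\mathcal C$.
\end{proof}

Being a simple eigenvalue of the restriction, $\mu$ extends
analytically in $(\lambda,\omega)$ to a neighborhood of the real
parameter set. By \eqref{part}, the limit $\psi_L$ exists, is even and
real-analytic on $\mathbb R$, and equals
\begin{equation}\label{psi}
\psi_L(a)=\frac L{\sqrt3\pi}
\left(\log\frac{\mu(e^{2\pi a})}{\mu(1)}-\frac{\pi a}L\right).
\end{equation}

\subsection{Functional relations}

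Here $\lambda$ may be complex. Put
\[
P_k(u):=\prod_{l=1}^Lw_k(u-\xi_l),\qquad
F(u):=\prod_{l=1}^L\sin(3\lambda-u+\xi_l)\sin(2\lambda+u-\xi_l).
\]
Let $\mathcal P$ be the span of the functions $e^{2iku}$,
$-L\le k\le L$.

\begin{proposition}[\cite{MP}]\label{fusion}
The matrices $T(u)$, $u\in\mathbb C$, commute, and
\begin{equation}\label{fus}
T(u)T(u+2\lambda)=F(u)T(u+\lambda)\quad\text{for }
u\in\{\xi_l,\ \xi_l+\lambda:1\le l\le L\}.
\end{equation}
\end{proposition}

Equation \eqref{fus} is the first relation of the fusion hierarchy in
\cite[Section 5]{MP}: the difference of its two sides is
$\prod_l\sin(u-\xi_l)\sin(u-\xi_l-\lambda)$ times a fused transfer
matrix, which is a Laurent polynomial in $e^{iu}$. These are
identities between diagrams, so they hold for every twist. Our weights
are those of \cite{MP} multiplied by $\sin2\lambda\sin3\lambda$, and
the identities extend to all parameters by analyticity.

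\begin{lemma}\label{spin}
There are matrices $\hat T(u)$, with entries in $\mathcal P$ and with
the same characteristic polynomials as $T(u)$, that satisfy
Proposition \ref{fusion} and have the following properties.
\begin{enumerate}
\item With $\epsilon=1/\omega$, the matrix $\epsilon\hat T(u)$ is a
polynomial in $\epsilon$. At $\epsilon=0$ it is triangular, with
diagonal entries $\prod_lw_{k_l}(u-\xi_l)$, where
$k\in\{-1,0,1\}^L$ and $\sum_lk_l=1$.
\item As $u\to+i\infty$,
$\hat T(u)/P_0(u)\to(1-\omega e^{2i\lambda}-\omega^{-1}e^{-2i\lambda})I$.
\item The characteristic polynomial is $\pi$-periodic in each $\xi_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
We orient the strands, following \cite{BKW}. Let
$q^{1/4}:=e^{i(\lambda+\pi/4)}$, so that $q+q^{-1}=n$. Give a factor
$q^{\pm1/4}$ to each left or right quarter-turn, and $\omega^{\pm1}$
to each rightward or leftward crossing of the seam. Summing over the
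oriented tiles of a row defines $\hat T(u)$ on sequences of spins
$k_l$ (up $=1$, vacant $=0$, down $=-1$) with sum $1$.

Let $J$ send a link state to the sum over the orientations of its
arcs, with the same factors and with the defect pointing up. Closed
loops are contractible, so each has total weight $n$. The total
turning and the signed number of seam crossings of an arc, or of the
defect line, are invariant under isotopy. Hence $JT(u)=\hat T(u)J$. As
$|q|\to\infty$, each column of $J$ is dominated by the entry in which
all arcs run from left to right. These entries define a bijection from
link states to spin sequences: the inverse repeatedly pairs a spin
$-1$ with a spin $+1$ that is the next unpaired nonzero spin in cyclic
order. So $J$ is invertible for generic parameters. The claims on the
characteristic polynomial and on Proposition \ref{fusion} follow, for
all parameters, by continuity. A row contains an even number of
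one-arc tiles, so the entries lie in $\mathcal P$.

At $\epsilon=0$ only rows with a right arrow on the seam remain. By
conservation of arrows, each partial sum of the upper spins is then at
least the corresponding sum of the lower spins. All these sums are
equal exactly when all horizontal arrows point right. This gives (1).

As $u\to+i\infty$, the one-arc tiles are negligible, and
$w_{\pm1}/w_0\to-e^{\pm2i\lambda}$. The rows with no horizontal arrows
contribute $I$. In the other rows all vertical sides carry an arrow.
The two ways of reversing this arrow have weights
$q^{\pm1/2}w_1+q^{\mp1/2}w_{-1}$, and they occur equally often. One of
these weights is $o(w_0)$, since $w_1/w_{-1}\to-q$. The two rows
without reversal give the other terms of (2).

Finally, adding $\pi$ to $\xi_l$ changes the sign of the one-arc tiles
at $l$. This conjugates $\hat T(u)$ by the diagonal matrix
$(-1)^{k_l}$.
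\end{proof}

\subsection{Basic properties of the kernels}

We return to \eqref{par}. The variables $y$ and $v$ are always related
by $v=3\lambda y/\pi$. Derivatives and convolutions refer to $y$.
Define
\begin{gather*}
p_\alpha(y):=\frac1\pi\arctan(\cot\alpha\tanh v),\qquad p:=p_\lambda,
\qquad\Theta:=p_{2\lambda}-p_\lambda,\qquad K:=\Theta',\\
r(y):=\frac1\pi\arctan\frac{2\sinh y}{\sqrt3},\qquad
\rho(y):=r'(y)=\frac{2\sqrt3}\pi\,\frac{\cosh y}{4\cosh^2y-1},\\
g(y):=\frac12\log\frac{\cosh2v-\cos4\lambda}{\cosh2v-1},\qquad
f(y):=\frac12\log\frac{(\cosh y+1)(2\cosh y+1)}{(\cosh y-1)(2\cosh y-1)}.
\end{gather*}
Then $p(\pm\infty)=\pm\beta$ and $\Theta(\pm\infty)=\mp\lambda/\pi$.
The functions $p,\Theta,r$ are holomorphic for $|\Im y|\le1/2$. In
this strip $p'$ and $K$ are $O(e^{-\gamma_0|\Re y|})$, where
$\gamma_0:=6\lambda/\pi\ge3/4$.

With $\hat\phi(k):=\int e^{ikv}\phi(y)\,dy$, standard residue
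computations give
\[
\widehat{p_\alpha'}(k)=\frac{\sinh((\pi/2-\alpha)k)}{\sinh(\pi k/2)},
\quad\hat\rho(k)=\frac1{2\cosh\lambda k-1},\quad
\frac{\hat g(k)}{\widehat{p'}(k)}=\frac{\hat f(k)}{\hat\rho(k)}
=\frac{2\pi^2\sinh\lambda k}{3\lambda k}.
\]
It follows that $1+\hat K=\widehat{p'}/\hat\rho$, and therefore
\begin{equation}\label{conv}
r+K*r=p,\qquad f+K*f=g .
\end{equation}

\begin{lemma}\label{kernel}
If $\lambda\ge\pi/6$, then $K<0$ and $\|K\|_1=2\lambda/\pi\le3/4$. If
$\lambda\le\pi/6$, then $\|K\|_1\le1/3$ and $\|K'\|_1<0.39$.
\end{lemma}

\begin{proof}
With $z=\cos2\lambda$ and $X=\cosh2v$,
\[
K=\frac{3\lambda\sin2\lambda}{\pi^2}
\left(\frac{2z}{X-\cos4\lambda}-\frac1{X-z}\right)
=\frac{3\lambda\sin2\lambda}{\pi^2}\,
\frac{(2z-1)X-1}{(X-\cos4\lambda)(X-z)} .
\]
This proves the first claim. For the second, we may assume
$\lambda<\pi/6$ by continuity, so that $1/2<z\le1/\sqrt2$. The
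derivative in $X$ vanishes only when $(X-\cos4\lambda)/(X-z)=\sqrt{2z}$.
So on $[0,\infty)$, $K$ rises from $K(0)<0$ to a positive maximum and
then falls to $0$. We have
\begin{gather*}
|K(0)|=\frac{3\lambda}{\pi^2\sin2\lambda}\le\frac1{\sqrt3\pi}<0.184,\\
\frac{\max K}{|K(0)|}=\frac{1+z}{1+2z}(\sqrt{2z}-1)^2
\le\frac34(2^{1/4}-1)^2<0.027 .
\end{gather*}
Hence $\|K'\|_1=2|K(0)|+4\max K<0.388$.

For $A>B>0$ and $s>0$ one has
$\arctan As-\arctan Bs\le\arcsin\frac{A-B}{A+B}$. Taking
$A=\cot\lambda$ and $B=\cot2\lambda$, we get
\[
\|K\|_1=4\max|\Theta|-\frac{2\lambda}\pi
\le\frac4\pi\arcsin\frac1{1+2\cos2\lambda}-\frac{2\lambda}\pi .
\]
The right side is convex in $\lambda$. It equals $1/3$ at $\pi/6$ and
is less than $0.3$ at $\pi/8$.
\end{proof}

Since $\|K\|_1<1$, the series $G:=K-K*K+K*K*K-\cdots$ converges in
$L^1(e^{\gamma|y|}dy)$ for some $0<\gamma<3/4$. The function $G$ is
even, and $G=K-K*G$ gives
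\begin{equation}\label{G}
|G|+|G'|+|G''|\le Ce^{-\gamma|y|},\qquad\int G=1-\frac\kappa2 .
\end{equation}

Let $\nu(y):=L(r(y)+1/2)$. Its inverse on $(0,L)$, and the derivative
of the inverse, are
\[
Y(\nu)=-\arsinh\Big(\frac{\sqrt3}2\cot\alpha\Big),\qquad
h(\nu)=\frac{\pi/L}{\sin\alpha\sqrt{1+\frac13\sin^2\alpha}},\qquad
\alpha=\frac{\pi\nu}L .
\]
The function $h$ is symmetric about $L/2$ and decreasing on $(0,L/2]$.
For bounded $\nu$, $\nu h(\nu)\to1$ uniformly as $L\to\infty$. With
$d(\nu):=\min\{\Re\nu,L-\Re\nu\}$, we have on $(0,L)$
\begin{equation}\label{asymp}
1/h(\nu)=L\rho(Y(\nu))\asymp Le^{-|Y(\nu)|}\asymp d(\nu).
\end{equation}
For a small absolute constant $c_1$, the function $Y$ is holomorphic
on $\Omega_0:=\{|\Im\nu|<2c_1d(\nu)\}$, and satisfies $|Y'|\le C/d$
and $|Y(\nu)-Y(\Re\nu)|<1/8$ there.

Given points $y_1,\dots,y_m$, we always write
\[
\nu_j:=\nu(y_j),\qquad\delta_j:=\nu_j-j,\qquad h_j:=h(\nu_j).
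\]

\begin{lemma}\label{riemann}
Let $y_1<\dots<y_m$. If $i\le j$ and $y_j\le0$, then
\begin{equation}\label{abel}
\sum_{k=i}^jh_k\le y_j-y_i+h_i\max_{i\le k\le j}(1+\delta_i-\delta_k),
\end{equation}
and the mirror inequality holds on $[0,\infty)$. Suppose in addition
that $|\delta_k|\le C$ and $d(\nu_k)\ge c$ for all $k$. Then
\begin{equation}\label{unit}
\sum_{y_k\in I}h_k\le C\quad\text{for every interval $I$ of length }1 .
\end{equation}
If, furthermore, $\sum_{y_k\in I}h_k\le|I|+D$ for all intervals
$I\subset[y-R,y+R]$, then
\begin{equation}\label{cake}
\sum_k|K(y-y_k)|h_k\le\|K\|_1+\frac D2\|K'\|_1+Ce^{-3R/4}.
\end{equation}
\end{lemma}

\begin{proof}
On $[\nu_i,\nu_j]$, the function
$\#\{k:\nu_i\le\nu_k\le\nu\}-(\nu-\nu_i)$ is at most the maximum in
\eqref{abel}. Integrating the decreasing function $h$ against its
differential, by parts, gives \eqref{abel}. This implies \eqref{unit}.
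For \eqref{cake}, bound the terms with $|y-y_k|>R$ by \eqref{unit}. In
the other terms write $|K|=\int_0^\infty1_{\{|K|>s\}}\,ds$, and use
that the number of components of $\{|K|>s\}$ has integral
$\|K'\|_1/2$.
\end{proof}

\section{Bethe roots of the Perron eigenvalue}\label{s3}

\subsection{A criterion for eigenvalues}

Call $(\lambda,u_1,\dots,u_m)\in\mathbb C^{m+1}$ \emph{admissible} if
$\sin2\lambda\ne0$ and
$u_j-u_k\notin\{0,\pm\lambda,\pm2\lambda\}+\pi\mathbb Z$ for $j\ne k$.
Put
\begin{gather*}
b(u):=\frac{\sin(\lambda+u)}{\sin(\lambda-u)},\qquad
B(u):=\prod_{j=1}^mb(u-u_j),\\
S(u):=\frac{b(u+\lambda)b(u-\lambda)}{b(u)},\qquad
S_j:=\prod_{k\ne j}S(u_j-u_k).
\end{gather*}
The usual Bethe expression \cite{Tar,WBN} is
\begin{equation}\label{Lam}
\Lambda(u):=\omega P_1(u)B(u)+P_0(u)\frac{B(u-\lambda)}{B(u-2\lambda)}
+\frac{P_{-1}(u)}{\omega B(u-3\lambda)} .
\end{equation}
With $\varphi(u):=\prod_l\sin(u-\xi_l)$ and $\epsilon=1/\omega$, the
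\emph{Bethe equations} are
\begin{equation}\label{BE}
\epsilon\,\varphi(u_j+\lambda)=(-1)^LS_j\,\varphi(u_j-\lambda),
\qquad1\le j\le m .
\end{equation}

\begin{lemma}\label{scalar}
For an admissible solution of \eqref{BE}, we have
$\Lambda\in\mathcal P$, and
$\Lambda/P_0\to1-\omega e^{2i\lambda}-\omega^{-1}e^{-2i\lambda}$ as
$u\to+i\infty$. If no $\xi_l-u_j$ lies in
$\{0,\pm\lambda,\pm2\lambda\}+\pi\mathbb Z$, then $\Lambda$ satisfies
\eqref{fus}.
\end{lemma}

\begin{proof}
Modulo $\pi$, the possible poles are $u_j+\lambda$ and $u_j+2\lambda$,
and they are simple. The residues are nonzero multiples of
\[
P_0(u_j+\lambda)-\omega S_jP_1(u_j+\lambda)\quad\text{and}\quad
P_{-1}(u_j+2\lambda)-\omega S_jP_0(u_j+2\lambda).
\]
These expressions are $\pm\omega\varphi(u_j-2\lambda)$ and
$\pm\omega\varphi(u_j+2\lambda)$ times the difference of the two sides
of \eqref{BE}. So $\Lambda$ is entire and $\pi$-periodic. Since
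$b\to-e^{\mp2i\lambda}$ at $\pm i\infty$, we get
$\Lambda\in\mathcal P$ and the stated limit.

Next, observe that
\[
\frac{w_1(u)w_0(u+2\lambda)}{w_1(u+\lambda)}
=\frac{w_1(u)w_{-1}(u+2\lambda)}{w_0(u+\lambda)}
=\frac{w_0(u)w_{-1}(u+2\lambda)}{w_{-1}(u+\lambda)}
\]
and that the common value is $\sin(3\lambda-u)\sin(2\lambda+u)$. Hence
three of the nine terms of $\Lambda(u)\Lambda(u+2\lambda)$ add up to
$F(u)\Lambda(u+\lambda)$. Each of the other six contains the factor
$\varphi(u)\varphi(u-\lambda)$. By assumption, no pole cancels the
zeros of this factor.
\end{proof}

We now regard \eqref{BE} as $m$ linear conditions on an arbitrary
element $\varphi$ of
$\mathcal Q:=\operatorname{span}\{e^{i(L-2k)u}:0\le k\le L\}$.

\begin{proposition}\label{criterion}
Suppose that, at an admissible solution of \eqref{BE}, these $m$
conditions are linearly independent. Then $\Lambda(u)$ is an
eigenvalue of $T(u)$ for every $u$.
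\end{proposition}

\begin{proof}
The admissible points $(\lambda,u_1,\dots,u_m,\epsilon)$ at which the
conditions are independent form the complement of a proper analytic
subset of $\mathbb C^{m+2}$. Here $\epsilon=0$ is allowed. The
solutions $\varphi\in\mathcal Q$ form a holomorphic vector bundle over
this connected set. Remove the proper analytic subset on which one of
the two extreme coefficients of $\varphi$ vanishes. We obtain a
connected complex manifold $\mathcal V$ that contains the given
solution.

On $\mathcal V$, $\varphi$ is a multiple of $\prod_l\sin(u-\xi_l)$,
where the $\xi_l$ are unique up to order and shifts by $\pi$. The
element $\epsilon\Lambda\in\mathcal P$ depends holomorphically on the
point of $\mathcal V$, as one sees by interpolating it at $2L+1$
generic values of $u$. Fix $u$, and take the product of
$\det(\epsilon\Lambda(u)-\epsilon\hat T(u))$ over all orderings of the
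$\xi_l$. By Lemma \ref{spin}(3) this is a holomorphic function on
$\mathcal V$. We show that every factor vanishes on a nonempty open
set. Then all elementary symmetric functions of the factors, which are
holomorphic for the same reason, vanish on $\mathcal V$, and the
proposition follows.

Choose generic $\lambda,\xi_1,\dots,\xi_L$, and put $\epsilon=0$ and
$u_j=\xi_j+\lambda$ for $j\le m$. The conditions read
$\varphi(\xi_j)=0$, so this is a point $o\in\mathcal V$. At $o$,
$\epsilon\Lambda$ equals
\[
\Lambda_0(u):=w_1(u-\xi_L)\prod_{l<L}w_0(u-\xi_l).
\]
Fix any ordering of the $\xi_l$ in $\hat T$. By Lemma \ref{spin}(1),
$\Lambda_0(u_0)$ is a simple eigenvalue of $\epsilon\hat T(u_0)$ at $o$
for generic $u_0$. Near $o$ it continues to a simple eigenvalue. By
commutativity, the corresponding eigenvector is an eigenvector of
every $\epsilon\hat T(u)$. Call its eigenvalue
$\Lambda_2\in\mathcal P$, and put $\Lambda_1:=\epsilon\Lambda$. Both
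tend to $\Lambda_0$ at $o$.

Take a point near $o$ with $\epsilon\neq0$. By \eqref{BE},
$\varphi(u_j-\lambda)\ne0$ there, so the last hypothesis of Lemma
\ref{scalar} holds. By Lemmas \ref{spin} and \ref{scalar},
$\Delta:=\Lambda_1-\Lambda_2$ satisfies $\Delta/P_0\to0$ at $+i\infty$
and
\[
\Delta(u)\Lambda_1(u+2\lambda)+\Lambda_2(u)\Delta(u+2\lambda)
=\epsilon F(u)\Delta(u+\lambda),\qquad u\in\{\xi_l,\xi_l+\lambda\}.
\]
View this as a linear system for $\Delta\in\mathcal P$, and consider
it at $o$. For each of the $2L$ points $u$, exactly one of $u$ and
$u+2\lambda$ is a zero of $\Lambda_0$, and all $2L$ zeros of
$\Lambda_0$ arise in this way. So a solution at $o$ is a multiple of
$\Lambda_0$, and the condition at infinity makes it zero. The system
remains injective near $o$. Hence $\Lambda_1=\Lambda_2$ there.
\end{proof}

\subsection{Real solutions}

From now on $\xi=0$ and $\omega=e^{2\pi i\tau}$. We look for roots
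$u_j=iv_j$ with $v_j=3\lambda y_j/\pi$. Distinct real $y_j$ are always
admissible. Define the \emph{counting function}
\begin{equation}\label{Z}
Z(y):=Lp(y)-\sum_{k=1}^m\Theta(y-y_k)+\frac L2-\tau .
\end{equation}
Since $b(iv)=e^{2\pi ip(y)}$ and $S(iv)=-e^{2\pi i\Theta(y)}$, the
equations \eqref{BE} say that all $Z(y_j)$ are integers. We will solve
\begin{equation}\label{logBE}
Z(y_j)=j,\qquad1\le j\le m .
\end{equation}
Note that
\begin{equation}\label{ends}
Z(-\infty)=\lambda/\pi-\tau,\qquad Z(+\infty)=L-\lambda/\pi-\tau .
\end{equation}
For real $y_j$ and $\tau$, put
\[
N(y):=\#\{k:y_k\le y\}+\tfrac12,\qquad\mathfrak e:=N-\nu,\qquad s:=N-Z .
\]
The sum in \eqref{Z} equals $K*(N-L/2)$. So \eqref{conv} gives
\begin{equation}\label{Ze}
Z=\nu-\tau-K*\mathfrak e,\qquad
s-\tau=\mathfrak e+K*\mathfrak e,\qquad
K*\mathfrak e=G*(s-\tau).
\end{equation}
We use $\delta=(\delta_j)$ as the unknown, with $y_j=Y(j+\delta_j)$.
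Then \eqref{logBE} becomes
\begin{equation}\label{fix}
\delta_j=\tau+\Phi_j(\delta),\qquad
\Phi_j(\delta):=(K*\mathfrak e)(y_j),
\end{equation}
and differentiation gives
\begin{equation}\label{DPhi}
(D\Phi)_{jk}=(K'*\mathfrak e)(y_j)\,h_j1_{\{j=k\}}-K(y_j-y_k)h_k .
\end{equation}

\begin{proposition}\label{real}
Let $\tau=0$. For all large $L$, \eqref{logBE} has a solution
$y_1<\dots<y_m$ that depends continuously on
$\lambda\in[\pi/8,3\pi/8]$ and at which $I-D\Phi$ is invertible. For
each fixed $\lambda$ and all large $L$, it satisfies
\begin{equation}\label{apriori}
|\delta_j|\le C,\qquad d(\nu_j)\ge c,\qquad\|(I-D\Phi)^{-1}\|\le C .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Case 1: $\pi/8\le\lambda\le\pi/6$.} All estimates in this case
are uniform in $\lambda$. On the cube $\|\delta\|\le1/4$ the points
$y_j$ are increasing and $|\mathfrak e|\le3/4$. Since $\|K\|_1\le1/3$,
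the map $\Phi$ sends the cube to itself.

The first term of \eqref{DPhi} has modulus at most
$\frac34h(\frac34)\|K'\|_1=(1+o(1))\|K'\|_1$. For the second term we
use Lemma \ref{riemann}. The last term of \eqref{abel} is at most
$h(\nu_1)(\nu_1+1/4)\le4/3+o(1)$ if $i=1$, and at most
$\frac32h(\frac74)=6/7+o(1)$ if $i\ge2$. An interval of bounded length
that contains $0$ can be cut there, and on it $h_k=O(1/L)$. So for
each fixed $R$, \eqref{cake} holds with $D=4/3+o(1)$, uniformly in
$y$. Letting $R\to\infty$, we get from Lemma \ref{kernel} that on the
cube
\[
\|D\Phi\|\le\|K\|_1+\frac53\|K'\|_1+o(1)\le\frac13+0.65+o(1)<0.99 .
\]
The unique fixed point in the cube has all the required properties.

\emph{Case 2: $\pi/6\le\lambda\le3\pi/8$.} The equations \eqref{logBE}
describe the critical points of
\[
\sum_j\int_0^{y_j}\Big(Lp+\frac L2-j\Big)
-\sum_{j<k}\int_0^{y_j-y_k}\Theta .
\]
The Hessian is $\mathcal H_{jk}=Z'(y_j)1_{\{j=k\}}+K(y_j-y_k)$. Its
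off-diagonal entries are negative, and its row sums are $Lp'(y_j)>0$.
So $\mathcal H$ is positive definite and $\mathcal H^{-1}$ has
nonnegative entries. Up to a bounded function of $(y_j)$, the
functional equals
\[
L\beta\sum_j|y_j|+\frac\lambda\pi\sum_{j<k}|y_j-y_k|
-\frac12\sum_{j<k}(y_k-y_j)\ \ge\ 2\beta\sum_j|y_j| .
\]
Hence there is a unique real solution. It is continuous in $\lambda$
and agrees with that of Case 1 at $\pi/6$. It is ordered because $Z$
is increasing. Also $I-D\Phi=\mathcal H\operatorname{diag}(h_j)$ is
invertible. It remains to prove \eqref{apriori} for $\lambda>\pi/6$.

By \eqref{ends} and monotonicity, $|s|\le1/2$. Then \eqref{Ze} and
$\|K\|_1\le3/4$ give $|\mathfrak e|\le2$. So $|\delta_j|\le3/2$ and
$Z'=L\rho+O(1)$.

Sum \eqref{logBE} over $j\le i$. Since $\Theta$ is odd, the result is
\[
\sum_{j\le i}\Big[L(p(y_j)+\beta)
+\sum_{k>i}\Big(\frac\lambda\pi-\Theta(y_j-y_k)\Big)\Big]=\beta i(i+1).
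\]
The bracket increases with $j$, so it is at least $2\beta$ for $j=i$.
For $i=1,2$, \eqref{asymp} therefore gives
\[
2\beta\le CLe^{y_i}+C\sum_{k>i}e^{\gamma_0(y_i-y_k)}
\le C\nu_i+C\nu_i^{\gamma_0}\sum_{k>i}\nu_k^{-\gamma_0}.
\]
Here $\gamma_0>1$ and $\nu_k\ge k-3/2$. Thus $\nu_1\ge c$, and by
symmetry $d(\nu_j)\ge c$ for all $j$.

Finally we bound the inverse. By \eqref{abel} and \eqref{asymp},
\eqref{cake} holds at $y=y_j$ with $D=Ce^Rh_j$. Also
$Z'(y_j)h_j=1+O(h_j)$. Since $\|K\|_1\le3/4$, there is a constant
$h_*>0$ such that $(\mathcal Hh)_j\ge1/8$ whenever $h_j\le h_*$. Let
$\tilde h_j:=\min\{h_j,h_*\}$. If $h_j\le h_*$, then
$(\mathcal H\tilde h)_j\ge(\mathcal Hh)_j\ge1/8$. Otherwise
$d(\nu_j)\asymp1$, so for large $L$ there is $k$ with $|y_k-y_j|\le C$
and $h_k\le h_*/2$. Then
\[
(\mathcal H\tilde h)_j=Lp'(y_j)h_*
+\sum_k|K(y_j-y_k)|(h_*-\tilde h_k)\ge c .
\]
Hence $\sum_k(\mathcal H^{-1})_{jk}\le C\tilde h_j\le Ch_j$, which is
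the last bound in \eqref{apriori}.
\end{proof}

\subsection{Identification of the eigenvalue}

Fix a large $L$. By the implicit function theorem, the solution of
Proposition \ref{real} extends to a real-analytic family of solutions
of \eqref{logBE}, indexed by $(\lambda,\tau)$ in a connected
neighborhood $U$ of $[\pi/8,3\pi/8]\times\{0\}$. We take $U$ so small
that $\mu(e^{2\pi i\tau})$ is analytic on it.

\begin{proposition}\label{ident}
On $U$ we have
$\Lambda(\lambda)=(2\sin^22\lambda\cos\lambda)^L\mu(e^{2\pi i\tau})$.
\end{proposition}

\begin{proof}
First take $\lambda=\pi/4$. The function $\sin^Lu$ satisfies
\eqref{BE}. So the conditions on $\varphi\in\mathcal Q$ say that
$\varphi/\sin^L$ takes equal values at $u_j+\pi/4$ and $u_j-\pi/4$.
This quotient ranges over all polynomials of degree at most $L$ in
$i\cot u$. Moreover $i\cot(u_j\pm\pi/4)=e^{\pm i\alpha_j}$ with
distinct $\alpha_j\in(0,\pi)$. The matrix
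$(\sin k\alpha_j)_{j,k\le m}$ is nonsingular, so the conditions are
independent. By Proposition \ref{criterion},
$\det(\Lambda(\lambda)-T(\lambda))=0$ near $(\pi/4,0)$, and hence on
all of $U$.

Next take $\lambda=\pi/3$ and $\tau=0$. (The integrable structure at
this point is studied in \cite{MKP}.) We claim that $y_j=Y(j)$. For
this choice the numbers $u_j$ are zeros of
\[
Q(u):=(\sin u+\sqrt3/2)^L-(\sin u-\sqrt3/2)^L .
\]
This trigonometric polynomial has degree $m$ and satisfies
$Q(u+\pi)=(-1)^mQ(u)$, so it is a multiple of $\prod_j\sin(u-u_j)$.
Put $\iota:=(-1)^L$, $Q_k:=Q(u+k\pi/3)$ and
$X_k:=(\sqrt2\sin(u/2+k\pi/6))^L$. Then $X_{k+6}=\iota X_k$ and
$Q_k=X_{k+1}X_{k+2}-\iota X_{k-2}X_{k-1}$. It follows that
\begin{equation}\label{lin}
X_0Q_0=X_{-2}Q_1+X_2Q_{-1},\qquad X_3Q_0=X_1Q_1+\iota X_{-1}Q_{-1}.
\end{equation}
Formula \eqref{Lam} becomes
\[
\frac{\Lambda(u)}{\sin^Lu}
=\frac{X_0X_3Q_0^2-X_1X_{-2}Q_1^2-\iota X_{-1}X_2Q_{-1}^2}{Q_1Q_{-1}}
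=X_1X_2+\iota X_{-2}X_{-1},
\]
where the last step uses the product of the identities \eqref{lin}.
Thus
\[
\Lambda(u)=\sin^Lu\,\big[(\sin u+\sqrt3/2)^L+(\sin u-\sqrt3/2)^L\big].
\]
This has no poles, so \eqref{BE} holds by the residue computation in
Lemma \ref{scalar}. The integers $Z(y_j)$ are increasing, and they lie
in $(0,L)$ by \eqref{ends}. So $Z(y_j)=j$, and the claim follows from
uniqueness.

In particular $\Lambda(\pi/3)=(3/4)^L2^L$. By Lemma \ref{perron}, the
proposition holds at $(\pi/3,0)$, and this eigenvalue is simple. Both
sides are eigenvalues of $T(\lambda)$, so they agree near
$(\pi/3,0)$. By analyticity they agree on $U$.
\end{proof}

\section{The winding angle}\label{s4}

In this section $\lambda$ is fixed and $L$ is large.

\subsection{Complex twist}

The size of $U$ may depend on $L$. The next lemma gives a disc that
does not. A superscript $0$ refers to $\tau=0$.

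\begin{lemma}\label{disc}
There is a constant $\tau_0>0$ such that the solution of \eqref{logBE}
extends holomorphically to $|\tau|<\tau_0$. It is real and increasing
in $j$ for real $\tau$. Moreover $|y_j-y_j^0|\le1/8$, and
\begin{equation}\label{Znu}
|Z(y)-\nu(y)|\le C\quad\text{for }|\Im y|\le1/4 .
\end{equation}
\end{lemma}

\begin{proof}
For complex $\delta$ with $\|\delta-\delta^0\|<c$, \eqref{apriori}
gives $|y_j-y_j^0|\le Ch_j^0\|\delta-\delta^0\|\le1/8$. By \eqref{Z}
and \eqref{Ze},
\[
\nu(y)-\tau-Z(y)=(K*\mathfrak e^0)(y)
+\sum_k\big[\Theta(y-y_k)-\Theta(y-y_k^0)\big].
\]
Since $\mathfrak e^0$ is bounded, \eqref{unit} shows that the right
side is $O(1)$ for $|\Im y|\le1/4$. Its value at $y_j$ is
$\Phi_j(\delta)$. So $\Phi$ is holomorphic and bounded on a ball of
fixed radius. Cauchy's estimate gives
$\|D\Phi(\delta)-D\Phi(\delta^0)\|\le C\|\delta-\delta^0\|$ on a
smaller ball. By \eqref{apriori}, for $|\tau|<\tau_0$ the map
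\[
\delta\mapsto\delta-(I-D\Phi(\delta^0))^{-1}
\big(\delta-\Phi(\delta)-\tau\mathbf 1\big)
\]
is a $\frac12$-contraction of a ball of fixed radius about $\delta^0$.
Its fixed point solves \eqref{fix}, is holomorphic in $\tau$, is real
for real $\tau$, and satisfies $\|\delta-\delta^0\|\le C|\tau|$. For
real $\tau$ the roots are ordered, because $\|\delta\|<1/2$ if
$\lambda\le\pi/6$ and $Z$ is increasing otherwise.
\end{proof}

\subsection{Uniform bounds on the eigenvalue}

For real $\tau$ and a function $\phi$, define the quadrature error
\[
\mathcal E(\phi):=\sum_{j=1}^m\phi(y_j)-\int_{\mathbb R}\phi Z'
=\int\phi\,ds .
\]
Let $f_1:=f-\sqrt3\pi\rho$. Expanding in powers of $1/\cosh y$ shows
that $f_1=O(e^{-3|\Re y|})$ as $|\Re y|\to\infty$. Set
\[
H_1(\tau):=L\,\mathcal E(\rho),\qquad
H_2(\tau):=\mathcal E(f_1)+\log|2\sin\pi Z(0)| .
\]
The second definition requires $Z(0)\notin\mathbb Z$, which ensures
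that no root is $0$.

At $u=\lambda$ the third term of \eqref{Lam} vanishes. The ratio of
the second term to the first is
$\omega^{-1}\prod_kS(-u_k)^{-1}=-e^{2\pi iZ(0)}$. Also
$|b(\lambda-u_j)|=e^{g(y_j)}$. So for small real $\tau$ with
$Z(0)\notin\mathbb Z$, Proposition \ref{ident} gives
\[
\log|\mu(e^{2\pi i\tau})|=2L\log x+\sum_jg(y_j)+\log|2\sin\pi Z(0)| .
\]
By \eqref{conv} and \eqref{Z},
$\sum_jg(y_j)=\sum_jf(y_j)+\int f\,(Lp'-Z')$. Therefore
\begin{equation}\label{mu}
\log|\mu(e^{2\pi i\tau})|=2L\log x+L\int fp'
+\frac{\sqrt3\pi}LH_1(\tau)+H_2(\tau).
\end{equation}

\begin{lemma}\label{holo}
The functions $H_1$ and $H_2$ extend holomorphically to
$|\tau|<\tau_0$. There $|H_1|\le C$ and $|H_2|\le CL^{-2}$.
\end{lemma}

\begin{proof}
We first invert $Z$ away from the ends. Let $A$ be a large fixed
half-integer, and let $\Omega:=\{d(\nu)>A/2,\ |\Im\nu|<c_1d(\nu)\}$.
By \eqref{Znu}, $Z\circ Y-\mathrm{id}$ is bounded by a constant $C_0$
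on $\Omega_0$. So its derivative is $O(1/d)$ within distance $C_0$ of
$\Omega$. By contraction, for each $\nu\in\Omega$ there is a unique
$\nu'$ with $|\nu'-\nu|\le C_0$ and $Z(Y(\nu'))=\nu$. Put
$\eta(\nu):=Y(\nu')$. Then $\eta$ is holomorphic in $(\nu,\tau)$,
injective in $\nu$ and real for real arguments, and
\[
\eta=Y+O(1/d),\qquad\eta(j)=y_j\ \ (A<j<L-A),\qquad\eta(\nu_*)=0,
\]
where $\nu_*:=Z(0)=L/2+O(1)$.

For half-integers $A_1<A_2$, write
$\Sigma_{A_1}^{A_2}\phi:=\sum_{A_1<j<A_2}\phi(j)-\int_{A_1}^{A_2}\phi$.
The Euler--Maclaurin formula gives
\begin{equation}\label{EM}
|\Sigma_{A_1}^{A_2}\phi|\le C\Big(|\phi'(A_1)|+|\phi'(A_2)|
+\int_{A_1}^{A_2}|\phi'''|\Big).
\end{equation}
Changing variables, we have
$\mathcal E(\phi)=\Sigma_A^{L-A}(\phi\circ\eta)+\mathcal E_\partial(\phi)$.
Here $\mathcal E_\partial(\phi)$ collects the roots with $d(j)<A$ and
the integrals over the horizontal half-lines going left from $\eta(A)$
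and right from $\eta(L-A)$. At all these points $|\Re y|\ge\log L-C$,
and $Z'=O(1)$ by \eqref{Znu}. So $\mathcal E_\partial(\rho)$ and
$\mathcal E_\partial(f_1)$ are holomorphic in $\tau$, and they are
$O(L^{-1})$ and $O(L^{-3})$ respectively.

On $\Omega$ we have $\rho\circ\eta=O(d/L)$. By Cauchy's estimate, its
first and third derivatives on $[A,L-A]$ are $O(1/L)$ and
$O(1/(Ld^2))$. Now \eqref{EM} proves the claim for $H_1$.

To treat the singularity of $f_1$, let
$\ell(\nu):=\frac12\log\big(4\sin^2(\pi(\nu-\nu_*)/L)\big)$. For real
$\nu_*$ we have $\sum_{j=1}^L\ell(j)=\log|2\sin\pi\nu_*|$ and
$\int_0^L\ell=0$. By periodicity,
\begin{equation}\label{H2}
H_2=\mathcal E_\partial(f_1)+\Sigma_{-A}^A\,\ell
+\Sigma_A^{L-A}(f_1\circ\eta+\ell).
\end{equation}
Within distance $cL$ of $[-L/3,L/3]$ modulo $L$, the function $\ell$
is holomorphic and bounded. So $\ell'''=O(L^{-3})$ on this interval.
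Also $\ell'=O(L^{-2})$ on $[-A,A]$, because $\nu_*=L/2+O(1)$. On the
part of $\Omega$ with $d\le L/3$ we have $f_1\circ\eta=O((d/L)^3)$.
Hence its third derivative is $O(L^{-3})$ for $A\le d\le L/4$, and so
is its first derivative at $A$ and $L-A$.

On the middle range, consider
$W:=4\sin^2(\pi(\nu-\nu_*)/L)\,e^{2f(\eta(\nu))}$. The double zero at
$\nu_*$ cancels the double pole, so $W$ is holomorphic. As a function
of $\nu/L$ near $[1/4,3/4]$, it converges as $L\to\infty$, uniformly
in $\tau$, to a holomorphic function that is positive on this
interval. So $f_1\circ\eta+\ell=\frac12\log W-\sqrt3\pi\rho\circ\eta$
is holomorphic in $(\nu,\tau)$ and bounded within distance $cL$ of
$[L/4,3L/4]$. Its third derivative is $O(L^{-3})$ there too. Thus
\eqref{H2} defines a holomorphic function of $\tau$, which is
$O(L^{-2})$ by \eqref{EM}.
\end{proof}

\subsection{Decoupling of the two ends}

Now let $\tau\in(-\tau_0,\tau_0)$ be real. The function $s=N-Z$ is
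bounded uniformly in $L$. By \eqref{ends}, its limits at $\pm\infty$
are
\[
s_\pm=\tau\mp\beta .
\]
Between the two ends it oscillates rapidly.

\begin{lemma}\label{osc}
If $|\phi|+|\phi'|\le e^{-\gamma|y|}$, then
\[
\Big|\int\phi s\Big|+\Big|\int\phi\,\Big(s^2-\frac1{12}\Big)\Big|
\le CL^{-\gamma/2}.
\]
\end{lemma}

\begin{proof}
The range $|y|>\frac12\log L$ contributes $O(L^{-\gamma/2})$. On the
remaining interval, \eqref{Znu} gives $Z'\asymp Le^{-|y|}$ and
$Z''=O(Z')$, and $s$ is $1/2$ minus the fractional part of $Z$. So
each of $s$ and $s^2-1/12$ has the form $V'(Z)$ with $V$ bounded and
periodic. Then
\[
\int_0^yV'(Z)=\Big[\frac{V(Z)}{Z'}\Big]_0^y
+\int_0^y\frac{V(Z)Z''}{(Z')^2}=O(L^{-1/2}).
\]
An integration by parts against $\phi$ finishes the proof.
\end{proof}

\begin{lemma}\label{square}
For real $\tau\in(-\tau_0,\tau_0)$,
\[
H_1(\tau)=\frac1{12}-\frac\kappa2(\tau^2+\beta^2)+O(L^{-\gamma/2}),
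\qquad Z(0)=\frac L2-\frac\kappa2\tau+O(L^{-\gamma/2}).
\]
\end{lemma}

\begin{proof}
The second formula follows from \eqref{Ze}, \eqref{G} and Lemma
\ref{osc}. For the first, let $\chi:=-\rho'/\rho$. As $y\to\pm\infty$,
the functions $\chi\mp1$, $\chi'$ and $\chi''$ are $O(e^{-2|y|})$. By
\eqref{Ze} we have $L\rho=Z'+G'*s$. Hence
\begin{equation}\label{two}
H_1=-\int L\rho's=\int\chi sZ'+\int\chi s\,(G'*s).
\end{equation}

At each root, $s$ jumps from $-1/2$ to $1/2$. So $s^2$ is continuous,
and $(s^2)'=-2sZ'$ off the roots. By Lemma \ref{osc},
\begin{equation}\label{first}
\int\chi sZ'=-\frac12\int\chi\Big(s^2-\frac1{12}\Big)'
=\frac1{12}-\frac{s_+^2+s_-^2}2+O(L^{-\gamma/2}).
\end{equation}

The last term of \eqref{two} is the limit, as $R\to\infty$ with $L$
fixed, of
\[
\int_{|y|<R}\int_{\mathbb R}\chi(y)s(y)G'(y-y')s(y')\,dy'\,dy .
\]
Since $\int_R^\infty G'(y-y')\,dy'=G(y-R)$, the part with $y'>R$ tends
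to $\frac12s_+^2\int G$. In the same way, the part with $y'<-R$ tends
to $\frac12s_-^2\int G$. Since $G'$ is odd, the part with $|y'|<R$
tends to
\[
\frac12\iint\big(\chi(y)-\chi(y')\big)G'(y-y')\,s(y)s(y')\,dy\,dy' .
\]
By \eqref{G}, the kernel $(\chi(y)-\chi(y'))G'(y-y')$ and its
derivative in $y$ are $O(e^{-\gamma(|y|+|y'|)})$. Indeed, either
$|y-y'|=|y|+|y'|$, or $y$ and $y'$ have the same sign and
$|\chi(y)-\chi(y')|\le Ce^{-2\min\{|y|,|y'|\}}$. Lemma \ref{osc},
applied in $y$, shows that the double integral is $O(L^{-\gamma/2})$.

Combining this with \eqref{first}, we get
\[
H_1=\frac1{12}-\Big(1-\int G\Big)\frac{s_+^2+s_-^2}2+O(L^{-\gamma/2}),
\]
and \eqref{G} completes the proof.
\end{proof}

\subsection{Proofs of Theorems \ref{t1}, \ref{t2} and Corollary \ref{c1}}

\begin{proof}[Proof of Theorem \ref{t2}]
The limit exists by \eqref{psi}. Since $\psi_L$ is even and real on
the real axis, it is real on the imaginary axis near $0$. By Lemma
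\ref{square}, the analytic function $\tau\mapsto Z(0)$ is not constant
for large $L$, so it is an integer only at isolated points. Taking
real parts in \eqref{psi} and using \eqref{mu}, we obtain
\[
\psi_L(i\tau)=H_1(\tau)-H_1(0)
+\frac L{\sqrt3\pi}\big(H_2(\tau)-H_2(0)\big)
\]
for real $\tau$ near $0$. By Lemma \ref{holo}, the right side is
holomorphic on $|\tau|<\tau_0$ and bounded uniformly in $L$. It
therefore extends $\psi_L$ to the disc $|a|<\tau_0$. The extension
agrees with $\psi_L$ on the whole real diameter, because $\psi_L$ is
real-analytic.

The function $\psi_L(i\tau)+\kappa\tau^2/2$ is uniformly bounded on
the disc. By Lemma \ref{square} it is $O(L^{-\gamma/2})$ for real
$\tau$. The two-constants theorem, applied in each half-disc, shows
that it is $O(L^{-c})$ for $|\tau|\le\tau_0/2$. Take $a_0=\tau_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Fix $L$. By \eqref{part} and Lemma \ref{perron}, for large $M$ the
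function
\begin{equation}\label{quasi}
\log E[e^{a\theta}]-t\psi_L(a)
\end{equation}
is holomorphic on a neighborhood of $0$ that does not depend on $M$,
and is bounded there uniformly in $M$. It vanishes at $0$. Cauchy's
estimate gives $\Var[\theta]/t\to\psi_L''(0)=:\sigma_L^2$. Taking
$a=ik/\sqrt t$ with $k$ real gives the CLT. By Theorem \ref{t2} and
Cauchy's estimate, $|\psi_L''(0)-\kappa|\le CL^{-c}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Since \eqref{quasi} is bounded, the $k$-th cumulant divided by $t$
tends to $\psi_L^{(k)}(0)$. For $k\ge3$ this tends to $0$ by Theorem
\ref{t2}.

Let $0<\zeta<\kappa a_0$. For large $L$ there is $a_L\in(0,a_0)$ with
$\psi_L'(a_L)=\zeta$ and $\psi_L''(a_L)>0$, and $a_L\to\zeta/\kappa$.
The function $\psi_L$ is finite and differentiable on $\mathbb R$. By
the G\"artner--Ellis theorem, $t^{-1}\log P[\theta\ge\zeta t]$
converges to $\psi_L(a_L)-a_L\zeta$ as $M\to\infty$. This tends to
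$-\zeta^2/(2\kappa)$ as $L\to\infty$.
\end{proof}

\end{document}
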